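\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
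\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Arithmetic mirror symmetry for polarized tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a smooth ample divisor in a complex abelian variety $A$, of any dimension and any polarization type. We prove that the split-closed derived Fukaya category of $A$ relative to $D$ is equivalent, over $\Z[[q]]$, to the category of perfect complexes on a semistable model $X$ of a product of Tate curves. At $q=0$ this identifies the split-closed exact Fukaya category of $A\setminus D$ with perfect complexes on the central fiber $X_0$, over $\Z$. We also prove that the derived wrapped Fukaya category of $A\setminus D$ is equivalent over $\Z$, without split-closure, to the bounded derived category of coherent sheaves on $X_0$. Generation and the wrapped equivalence are deduced from the regularity of the total space $X$.
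\end{abstract}
\maketitle

\section{Introduction}

Lekili and Perutz \cite{LP} showed that homological mirror symmetry for the 2-torus holds over the integers and extends across the large volume limit. The Fukaya category relative to a point is mirror to the Tate curve over $\Z[[q]]$, and the exact and wrapped categories of the punctured torus are mirror to perfect and coherent complexes on the nodal fiber. They expected a similar refinement in higher dimensions. We establish it here for tori of every dimension, relative to an arbitrary smooth ample divisor.

A polarized torus is symplectically a product of 2-tori, but the result is not obtained by taking products. When $n\geq 2$, the complement of a smooth theta divisor has Euler characteristic $(-1)^n n!$, whereas a product of $n$ once-punctured tori has Euler characteristic $(-1)^n$. Correspondingly, the fiber product of $n$ Tate curves is a singular scheme, and the mirror turns out to be a semistable regular model of its generic fiber.

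\subsection{Statement}
Throughout, $R=\Z[[q]]$. Let $A$ be a complex abelian variety of dimension $n\geq 1$, let $D\subset A$ be a smooth ample divisor of type $(d_1,\dots,d_n)$, and put $M=A\setminus D$. A positively curved Hermitian metric on $\cO(D)$ gives a K\"ahler form $\omega$ in the class dual to $D$, and a primitive $\lambda$ on $M$. We use a holomorphic volume form on $A$ to define gradings. There are then three $A_\infty$-categories:
\begin{itemize}
\item the Fukaya category $\cF(M)$ of closed exact Lagrangian branes, over $\Z$;
\item the wrapped Fukaya category $\cW(M)$, over $\Z$;
\item the relative Fukaya category $\cF(A,D)$, over $R$, as constructed by Perutz and Sheridan \cite{PS}. Its objects are branes of $\cF(M)$ with bounding cochains, and a polygon $u$ has weight $q^{u\cdot D}$.
\end{itemize}

Put $\Gamma=d_1\Z\oplus\dots\oplus d_n\Z\subset\Z^n$. Let $\cT$ be a $\Gamma$-invariant triangulation of $\R^n$ by unimodular lattice simplices. We require its top-dimensional simplices to be the maximal domains of linearity of a convex function $\phi$ such that $\phi(\Z^n)\subset \Z$, $\phi(0)=0$, and $\phi(x+\gamma)-\phi(x)$ is affine in $x$ for each $\gamma\in\Gamma$. Such data exist for every $\Gamma$. One can take
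\[ \phi(x)=\sum_i \phi_{\mathrm{Tate}}(x_i)+\sum_{i<j}\phi_{\mathrm{Tate}}(x_i-x_j), \]
where $\phi_{\mathrm{Tate}}$ linearly interpolates the values of $t(t-1)/2$ at the integers.

Mumford's construction, recalled in Section \ref{sec:mumford}, produces from these data a regular scheme $X$, flat and projective over $R$, with an ample line bundle $\cO(1)$ and a section $o$. The central fiber $X_0=X|_{q=0}$ is a normal crossing union of toric schemes over $\Z$. Over $\Z((q))$, $X$ is the product of the Tate curves $E(q^{d_i})=\mathbb G_m/q^{d_i\Z}$.

\begin{main}\label{thm:main}
For every $(A,D)$ and every $(\cT,\phi)$ as above, there is an $R$-linear $A_\infty$-functor $\Psi$ from $\cF(A,D)$ to the dg category of perfect complexes on $X$ with the following properties.
\begin{enumerate}
\item[(i)] There are exact Lagrangian tori $L_k$ $(k\in\Z)$ and $L_\infty$ in $M$ with $\Psi(L_k)\simeq\cO(k)$ and $\Psi(L_\infty)\simeq\cO_o$.
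\item[(ii)] $\Psi$ induces an equivalence $D^\pi\cF(A,D)\to\Perf(X)$.
\item[(iii)] Its specialization to $q=0$ induces a $\Z$-linear equivalence $D^\pi\cF(M)\to\Perf(X_0)$.
\item[(iv)] The latter extends to a $\Z$-linear equivalence $D\cW(M)\to D^b\Coh(X_0)$. In particular, $D\cW(M)$ is split-closed.
\end{enumerate}
\end{main}

The equivalences are induced by quasi-equivalences of $A_\infty$-categories. No prime is inverted, and there is no change of the variable $q$. Since $X$ is flat over $R$, and the $\cO(k)$ remain split-generators after base change, we obtain the following.

\begin{cor}
For any commutative $R$-algebra $\Lambda$, one has $D^\pi(\cF(A,D)\otimes_R\Lambda)\simeq\Perf(X_\Lambda)$. If $q$ is invertible in $\Lambda$, for instance if $\Lambda$ is a Novikov field of any characteristic, then $X_\Lambda=\prod_i E(q^{d_i})_\Lambda$.
\end{cor}

\begin{rmk}
For $n=d_1=1$, Theorem \ref{thm:main} gives the three equivalences of \cite[Theorem A]{LP}, with one difference. It is also shown there that $D\cF(M)$ is split-closed. We do not know whether this is so for $n\geq2$.
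\end{rmk}

\medskip\noindent\textbf{Comparison to earlier work.}
Lekili and Polishchuk \cite{LPol} treated $n=1$ with any number of points. They allow a separate variable for each point, whereas we set these variables equal. For $n\geq 2$ the divisor is connected, so there is only one variable, and to our knowledge Theorem \ref{thm:main} is new in all these dimensions. Mirror symmetry for higher-dimensional tori over $\C$ or a Novikov field has been studied extensively \cite{KS,Fuk,AS,AboFam,ACLL}. Those results involve neither $D$ nor the fiber $q=0$.

Gammage and Shende \cite{GS} use microlocal sheaves to prove wrapped mirror symmetry for unions of toric varieties such as $X_0\otimes\C$. Their symplectic manifold is built by handle attachment. Theirs is the closest predecessor of (iv), but we do not use it, and we never compute a skeleton for $M$. For Calabi--Yau hypersurfaces in toric varieties, arithmetic and positive-characteristic results are due to Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite{GHHPS1,GHHPS2}. The proof in \cite{GHHPS2} starts from a wrapped equivalence, deforms it, and proves generation after passing to a Novikov field. Ours runs in the opposite direction, and proves generation over $R$.

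\medskip\noindent\textbf{Outline of method and algebraic results.}
The arguments of \cite{LP,LPol} classify $A_\infty$-structures on a small algebra by means of curves of genus one. We replace this classification by two other ingredients.

The first is Theorem \ref{thm:recognition}, the main result of Part I. Roughly, it says that if $\Perf(X)$ embeds in a relative Fukaya category, with $X$ \emph{regular} and projective over $R$, then the embedding is an equivalence and the wrapped category of the complement is $D^b\Coh(X_0)$. The first-order deformation class acts on the wrapped category by an operator $b$ of degree 2. Regularity forces the cones of $b$ to be perfect, and these cones determine everything else because wrapped Floer cohomology is bounded below. For $n=1$ the wrapped category is recovered from the compact one in \cite{LP,LPol}. Our use of $\HH^0$ to exclude an orthogonal summand is borrowed from automatic generation \cite{PSauto,GanAuto}.

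The second ingredient, in Part II, is an estimate for convex functions. It shows that the graphs of the differentials of suitable smoothings of $-k\phi$ all avoid one smooth holomorphic theta divisor, and are exact in its complement. These graphs are periodic versions of Abouzaid's tropical Lagrangian sections \cite{AboTor}, and their Floer products give the homogeneous coordinate ring of $X$. Recovering a mirror from such a ring is an established method; see \cite{AZ,LP}, and \cite{BH} for recent work on a program of Perutz and Siebert. Finally, components of real loci provide enough non-compact Lagrangians to remove the split-closure in (iv).

\part{Algebraic aspects}

\section{Background material}

Our conventions follow \cite{SeiBook}. All $A_\infty$-categories and modules are $\Z$-graded and cohomologically unital, and we use models that are free over the ground ring. We write $D\mathcal C=H^0(\tw\mathcal C)$, and $D^\pi\mathcal C$ for its split-closure, which we identify with the homotopy category of perfect right modules. We need four general facts.

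\begin{enumerate}
\item[(B1)] Let $Y$ be projective over a noetherian ring, with $\cO(1)$ ample. The $\cO(k)$ split-generate $\Perf(Y)$, and modules over their dg category are the same as quasi-coherent complexes (see \cite{BV}). A complex $E$ lies in $D^b\Coh(Y)$ if and only if the total cohomology $H^*(E(k))$ is finitely generated for each $k$. For the `if' direction, push forward to a projective space and apply Beilinson's resolution of the diagonal.

\item[(B2)] (Oppermann--\v S\v tov\'\i\v cek \cite{OS}.) For $Y$ as in (B1), a thick subcategory of $D^b\Coh(Y)$ which contains $\Perf(Y)$ and has a strong generator is all of $D^b\Coh(Y)$. A strong generator is an object from which every other is obtained using finite sums, shifts, summands and a uniformly bounded number of cones.

\item[(B3)] A split-generator $\mathsf G$ whose endomorphism algebra is homologically smooth over $\Z$ is a strong generator. Indeed, suppose that the diagonal bimodule is built from the free one in $N$ steps. Then any module $K$ is built in $N$ steps from $\hom(\mathsf G,K)\otimes^{\mathbb L}_\Z\mathsf G$. Since $\Z$ has global dimension one, it is built in $2N$ steps from sums of shifts of $\mathsf G$. For perfect $K$, finite sums suffice \cite[Prop.~2.2.4]{BV}.

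\item[(B4)] (Thomason \cite{Tho}.) If $K_0(D\mathcal C)\to K_0(D^\pi\mathcal C)$ is surjective, then $D\mathcal C$ is split-closed.
\end{enumerate}

A Hochschild cocycle $\beta$ of degree 2 for $\mathcal C$ acts on each module $N$ by a closed morphism $\beta_N\colon N\to N[2]$, with components
\begin{equation}\label{eq:char}
 \sum\pm\,\mu_N(\,\cdot\,,a_d,\dots,\beta(a_{i+j},\dots,a_{i+1}),\dots,a_1).
\end{equation}
On the derived category of modules this is a natural transformation, compatible with shifts, which depends only on the class of $\beta$. By its formula, it commutes with restriction to full subcategories.

\section{Line bundles on Mumford degenerations}\label{sec:mumford}

The material of this section is classical \cite{Mum,Kun,AN}. We put it in a form suited to Floer theory.

\subsection{The construction}
Let $\Aff$ be the group of functions $\ell(x)=u\cdot x+a$ with $u\in\Z^n$ and $a\in\Z$. For a function $g$ on $\R^n$, put $g^\gamma(x)=g(x+\gamma)$. `Periodic' will mean $\Gamma$-periodic, and `PL' will mean affine on each simplex of $\cT$.

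Let $\beta_\gamma\in\Z^n$ be the slope of $\phi^\gamma-\phi\in\Aff$. The pairing $\beta_\gamma\cdot\gamma'=\phi(\gamma+\gamma')-\phi(\gamma)-\phi(\gamma')$ is symmetric and bilinear. It is positive definite, because $0$ is a vertex of $\cT$ and so $\beta_\gamma\cdot\gamma=\phi(\gamma)+\phi(-\gamma)>0$ for $\gamma\neq0$. Hence there is a quadratic polynomial $Q$, with positive definite Hessian, such that $\phi-Q$ is periodic.

Write $\chi^\ell=z^uq^a$. The cones over the simplices $\sigma\times\{1\}$, for $\sigma\in\cT$, define a toric scheme $\widetilde X\to\Spec\Z[q]$ with charts
\[ U_\sigma=\Spec\Z[\chi^\ell:\ell\in\Aff,\ \ell|_\sigma\geq0]. \]
For $\sigma$ of top dimension, $U_\sigma=\Spec\Z[t_0,\dots,t_n]$ and $q=t_0\cdots t_n$. The closed stratum $X_\sigma$ belonging to a simplex $\sigma$ is a smooth projective toric scheme over $\Z$. Let $\cO(k)$ be the line bundle whose sections over $U_\sigma$ have as basis the symbols $\chi^g$, for $g\in k\phi+\Aff$ with $g|_\sigma\geq0$. By convexity, $\cO(1)$ is ample on every $X_\sigma$. The group $\Gamma$ acts on all of this by $\chi^g\mapsto\chi^{g^\gamma}$, and it permutes the strata freely.

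The quotient by $\Gamma$ of the $q$-adic completion of $\widetilde X$ is a proper formal scheme with an ample line bundle. We define $X$ to be its algebraization; its restriction to $\Z((q))$ is $\mathbb G_m^n/q^\Gamma$ \cite{Mum}. The scheme $X$ is flat and projective over $R$. It is regular, since its closed points lie in $X_0$ and its completed local rings there are those of $\widetilde X$. The invariant form $\bigwedge_i dz_i/z_i$ trivializes the dualizing sheaf of $X_0$. The section $o$ is given by $z=1$ in the chart $U_{\{0\}}=\Spec\Z[z^{\pm1},q]$.

\subsection{Theta-functions}
For $k>0$, put
\[ \Theta_k=\{g\in k\phi+\Aff:\min g=0\}. \]
The zero set of any $g\in\Theta_k$ is a simplex of $\cT$, so $\Gamma$ acts freely on $\Theta_k$. The sum $\vartheta_g=\sum_{\gamma\in\Gamma}\chi^{g^\gamma}$ converges $q$-adically on each chart, and defines a section of $\cO(k)$ over $X$. Multiplying two such sums gives
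\begin{equation}\label{eq:theta}
 \vartheta_h\vartheta_g=\sum_{\gamma\in\Gamma}q^{\min(g+h^\gamma)}\,\vartheta_{\langle g+h^\gamma\rangle},\qquad\text{where }\langle f\rangle=f-\min f.
\end{equation}
In the trivialization $\chi^{k\phi}$ over $U_{\{0\}}$, we have
\begin{equation}\label{eq:thetalocal}
 \vartheta_g=\sum_{\gamma\in\Gamma}q^{g(\gamma)}z^{u(g^\gamma)},\qquad\text{where $u(g^\gamma)$ is the slope of $g^\gamma-k\phi$.}
\end{equation}

\begin{lem}\label{lem:cohomology}
For any field $\K$, the fiber $X_\K=X_0\otimes\K$ has $\dim H^i(X_\K,\cO)=\binom ni$. For $k>0$, the sheaf $\cO(k)$ has no higher cohomology, and the $\vartheta_g$ with $g\in\Theta_k/\Gamma$ form a basis for its sections. This holds both on $X_\K$ and, over $R$, on $X$. Moreover $H^0(X,\cO)=R$.
\end{lem}
\begin{proof}
The central fiber of $\widetilde X$ has simple normal crossings, so its structure sheaf is resolved by those of the closed strata. This resolution descends to $X_\K$. For $k\geq0$, the bundle $\cO(k)$ has no higher cohomology on the toric varieties $X_{\sigma,\K}$. Hence $H^*(X_\K,\cO(k))$ is computed by a complex whose $i$th term is $\bigoplus H^0(X_{\sigma,\K},\cO(k))$, summed over the $i$-simplices of $\cT/\Gamma$.

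For $k=0$, this is the cellular cochain complex of $\R^n/\Gamma$. For $k>0$, the space $H^0(X_{\sigma,\K},\cO(k))$ has basis $\{\chi^g: g\in\Theta_k,\ g|_\sigma=0\}$. The complex is therefore the sum, over $g\in\Theta_k/\Gamma$, of the cochain complexes of the simplices $g^{-1}(0)$. This proves the claims over $\K$. The maximal ideals of $R$ are the ideals $(p,q)$, so the remaining claims follow by cohomology and base change.
\end{proof}

We write $S=\bigoplus_{k\geq0}H^0(X,\cO(k))$, so that $X=\Proj S$.

\subsection{Grothendieck groups}
Let $G_0$ denote the Grothendieck group of coherent sheaves. The next lemma is needed only in Section \ref{sec:wrapped}.

\begin{lem}\label{lem:G0}
\begin{enumerate}
\item[(a)] $G_0(X_0)$ is generated by the push-forwards of line bundles on the $X_v$, for $v\in\Z^n$.
\item[(b)] The class in $G_0(X_v)$ of a torus-equivariant coherent sheaf $E$ is determined by the ranks of the weight spaces of $H^0(E(k))$ for $k\gg0$.
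\end{enumerate}
\end{lem}
\begin{proof}
(a) The scheme $X_0$ is stratified by split tori over $\Z$, each of which has $G_0=\Z$. So the push-forwards of the $\cO_{X_\sigma}$ generate. If $v$ is a vertex of $\sigma$, then $\cO_{X_\sigma}$ has a Koszul resolution by sums of line bundles on $X_v$.

(b) The scheme $X_v$ is paved by affine spaces over $\Z$. Their closures generate $G_0(X_v)$ and give a basis of $G_0(X_{v,\C})$, so we may work over $\C$. By the localization formula, the character of $H^0(E(k))$ for $k\gg0$ is
\[ \sum_p z^{ku_p}\,[E]_p\big/\lambda_{-1}(T_p^*), \]
where $p$ runs over the fixed points and $u_p$ is the weight of $\cO(1)$ at $p$. The $u_p$ are distinct, by ampleness. By Vandermonde's determinant, these characters determine the restrictions $[E]_p$. The equivariant Grothendieck group is free over the representation ring, again by the paving, so the localization theorem shows that the $[E]_p$ determine $[E]$.
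\end{proof}

\section{Regular total spaces and coherent sheaves}

Let $\cA$ be an uncurved $A_\infty$-category over $R$ whose hom-spaces are free of finite total rank, and let $\cA_0=\cA/q$. After choosing bases, we can write its operations as $\mu=\mu_0+q\mu_1+\cdots$. Then $\mu_1$ is a Hochschild cocycle for $\cA_0$. We call $\kappa=[\mu_1]\in\HH^2(\cA_0)$ the \emph{deformation class}.

\begin{main}\label{thm:recognition}
Let $X$ be any non-empty regular scheme, flat and projective over $R$. Suppose that $\cA$ is quasi-equivalent over $R$ to a full split-generating subcategory of the dg category of perfect complexes on $X$. Let $\cW$ be an $A_\infty$-category over $\Z$ which contains $\cA_0$ as a full subcategory, and assume the following.
\begin{enumerate}
\item[(a)] $\cW$ has a split-generator whose endomorphism algebra is homologically smooth.
\item[(b)] $\Hom^*(K,K')$ is bounded below for all $K,K'\in D^\pi\cW$.
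\item[(c)] For $L\in\cA_0$ and $K\in D^\pi\cW$, the group $\Hom^*(L,K)$ is finitely generated, and if it is zero then so is $\Hom^*(K,L)$.
\item[(d)] $\HH^0(\cW\otimes\K)=\K$ for every prime field $\K$.
\item[(e)] $\kappa$ is the restriction of a class $b\in\HH^2(\cW)$.
\end{enumerate}
Then restriction of modules to $\cA_0$ gives an equivalence
\[ \res\colon D^\pi\cW\to D^b\Coh(X_0), \]
extending $D^\pi\cA_0\simeq\Perf(X_0)$. Every object $K$ with $\Hom^*(K,K)$ bounded lies in $D^\pi\cA_0$.

Furthermore, let $\cF$ be an uncurved $R$-linear $A_\infty$-category, with hom-spaces free of finite total rank, containing $\cA$ as a full subcategory. If $\cA_0\subset\cW$ extends to a cohomologically full and faithful functor $\cF/q\to\cW$, then $\cA$ split-generates $\cF$.
\end{main}

By flatness and (B1), modules over $\cA$ and $\cA_0$ are quasi-coherent complexes on $X$ and $X_0$ respectively. Regularity enters through the next lemma. Its proof is an $A_\infty$ version of the Shamash--Eisenbud construction \cite{Eis}.

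\begin{lem}\label{lem:shamash}
Let $N$ be an $\cA_0$-module such that $H^*N(L)$ is finitely generated for each $L$. Then the cone of $\kappa_N\colon N\to N[2]$ is perfect.
\end{lem}
\begin{proof}
Put $N_R=N\otimes_\Z R$, and consider the bar comodule $N_R\otimes T(\cA[1])$. Let $\partial$ be the coderivation formed from the operations of $N$, extended $R$-linearly, and those of $\cA$. Then $\partial^2$ is a comodule map which vanishes modulo $q$. So $\partial^2=qc$ for a comodule map $c$ commuting with $\partial$. Modulo $q$, the components of $c$ are given by \eqref{eq:char} with $\beta=\mu_1$. The operator
\[ \begin{pmatrix}\partial&q\\-c&-\partial\end{pmatrix} \]
has square zero, and so makes $\widetilde N=N_R\oplus N_R[1]$ an $\cA$-module.

The complex $\widetilde N(L)$ is the cone of $q$ on $N_R(L)$, so its cohomology is $H^*N(L)$. By (B1), $\widetilde N$ corresponds to an object of $D^b\Coh(X)$. Since $X$ is regular, $\widetilde N$ is perfect. Hence $\widetilde N/q$ is a perfect $\cA_0$-module, and it is a shift of the cone of $\kappa_N$.
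\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recognition}]
Let $\cP=D^\pi\cA_0\subset D^\pi\cW$. By (c) and (B1), $\res$ takes values in $D^b\Coh(X_0)$. By Yoneda's lemma,
\begin{equation}\label{eq:yoneda}
\Hom(P,K)=\Hom(\res P,\res K)\qquad(P\in\cP,\ K\in D^\pi\cW).
\end{equation}

\emph{Step 1: torsion objects.} Call $K$ \emph{torsion} if $b_K$ is nilpotent. This holds whenever $\Hom^*(K,K)$ is bounded, in particular for $K\in\cP$. For any $K$ and $m\geq1$, choose a triangle
\[ K_m\xrightarrow{\ \iota_m\ }K\xrightarrow{\ b^m\ }K[2m]\longrightarrow K_m[1]. \]
Naturality of $b$ shows that $b^{2m}$ vanishes on $K_m$. It also shows that any morphism from a torsion object to $K$ factors through $\iota_m$ for all large $m$. In particular, a torsion object $K$ is a summand of some $K_m$. By (b), for any $Y$,
\begin{equation}\label{eq:approx}
 \iota_m^*\colon\Hom(K,Y)\to\Hom(K_m,Y)\quad\text{is bijective for }m\gg0.
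\end{equation}

By (e) and Lemma \ref{lem:shamash}, $\res K_1$ is perfect. By the octahedral axiom, so is $\res K_m$. Therefore $\res Z$ is perfect for every torsion object $Z$. By \eqref{eq:yoneda} there is then a morphism $Z'\to Z$, with $Z'\in\cP$, whose cone $Z''$ satisfies $\Hom^*(\cP,Z'')=0$. By (c), $\Hom^*(Z'',\cP)=0$ too. Thus $Z=Z'\oplus Z''$, and the projectors $e_Z$ onto $Z'$ commute with all morphisms between torsion objects.

\emph{Step 2: extending the projectors.} We claim that every object $K$ has a unique endomorphism $e_K$ such that
\begin{equation}\label{eq:central}
 e_K\,g=g\,e_Z\quad\text{for every $g\colon Z\to K$ with $Z$ torsion.}
\end{equation}
For large $m$, \eqref{eq:approx} gives a unique solution of the single equation with $g=\iota_m$. That solution satisfies \eqref{eq:central} for every $g$ which factors through $\iota_m$. As $\iota_m$ factors through $\iota_{m+1}$, the solution is independent of $m$. The claim follows.

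By \eqref{eq:approx}, a morphism out of $K$ vanishes if its composites with all such $g$ vanish. Applying this to $e_K^2-e_K$, and to $e_Yf-fe_K$ for $f\colon K\to Y$, shows that $e$ is a natural idempotent. It commutes with shifts, by uniqueness. So $D^\pi\cW$ is an orthogonal sum $\cW'\oplus\cW''$, with $e=1$ on $\cW'\supset\cP$ and $e=0$ on $\cW''$.

\emph{Step 3: $\cW''=0$.} The endomorphism algebra of a split-generator is now quasi-isomorphic to a product $B'\times B''$. Hence, with derived tensor products,
\[ \HH^0(\cW\otimes\K)=\HH^0(B'\otimes\K)\times\HH^0(B''\otimes\K). \]
The first factor is non-zero, because $\cW'\supset\Perf(X_0)$ and $X_0\otimes\K$ is non-empty. By (d) the second factor is zero, so $B''\otimes\K$ is acyclic. A complex of abelian groups which becomes acyclic over $\mathbb Q$ and over every $\mathbb F_p$ is acyclic. Thus $\cW''=0$, and \emph{every torsion object lies in $\cP$}.

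\emph{Step 4: $\res$ is an equivalence.} Given $K$ and $Y$, for large $m$ we have
\[ \Hom(K,Y)=\Hom(K_m,Y)=\Hom(\res K_m,\res Y)=\Hom(\res K,\res Y). \]
The middle equality is \eqref{eq:yoneda}. The last holds because $\Ext$ groups between bounded coherent complexes are bounded below. So $\res$ is fully faithful. Its essential image is thick and contains $\Perf(X_0)$, and it has a strong generator by (a) and (B3). By (B2), it is all of $D^b\Coh(X_0)$.

\emph{Step 5: generation over $R$.} Let $K\in\cF$. By (B1), the $\cA$-module $\hom(-,K)$ belongs to $D^b\Coh(X)=\Perf(X)$. So there is a morphism $K'\to K$, with $K'\in D^\pi\cA$, whose cone $K''$ is right orthogonal to $\cA$. The reduction of $K''$ modulo $q$ is an object of $D^\pi\cW$ killed by $\res$, hence zero. Thus $\hom(K'',K'')$ is a perfect complex of $R$-modules with acyclic reduction. Since $q$ lies in the Jacobson radical of $R$, Nakayama's lemma gives $K''=0$.
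\end{proof}

\part{Symplectic geometry and the mirror functor}

\section{Fukaya categories}

\subsection{The relative Fukaya category}\label{sec:relative}
Let $s$ be a section of $\cO(D)$ vanishing on $D$. The function $-\log\|s\|$ is exhausting and strictly plurisubharmonic on $M$, with no critical points near $D$. A large sublevel set $W$ is therefore a Stein domain, with Liouville form $\lambda$. The categories $\cF(M)\subset\cW(M)$ are those of its completion $\widehat M$. Branes carry gradings and Pin structures.

Perutz and Sheridan \cite{PS} construct a curved deformation of $\cF(M)$ over $R$, with hom-spaces free of finite rank. We give it the $\Z$-grading defined by the volume form. Its operations count perturbed holomorphic polygons $u$ in $A$, with weight $q^{u\cdot D}$, and those with $u\cdot D=0$ lie in $W$. The perturbations may depend on \emph{stabilizing points}, where $u$ meets auxiliary divisors; these divisors are homologous in $A\setminus W$ to multiples of $D$. We write $\cF(A,D)$ for the associated uncurved category of cohomologically unital bounding cochains. Up to quasi-equivalence it is independent of $W$, of the metric and of the perturbations \cite[Section 1]{PS}. Bounding cochains are divisible by $q$, so $\cF(A,D)/q\to\cF(M)$ is full and faithful.

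Call a connected Lagrangian $L$ \emph{incompressible} if $\pi_1(L)\to\pi_1(A)$ is injective. Then $\pi_2(A,L)=0$. We define $\hom(L,L)$ using a small Morse function, so that all polygons with boundary on $L$ alone have $u\cdot D=0$. Consequently $L$, with the zero bounding cochain, is an object of $\cF(A,D)$.

\subsection{The wrapped category}
Identify a neighborhood $U$ of $D$, disjoint from $W$, with a standard symplectic disc bundle. After changing $\lambda$ by an exact form supported near $D$, we have $\lambda=r\alpha$ on $U\setminus D$. Here $\alpha$ is a connection form on the circle bundle, and $r\leq1$ generates the circle action, with $D=\{r=1\}$. So the contact boundary of $\widehat M$ has a 1-periodic Reeb flow (see \cite[Section 4]{SeiBias}). A full turn of this flow raises Floer degrees by $2(1-a)$, where $a$ is the order of the pole of the volume form along $D$ \cite{GP2}. In our case $a=0$.

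\begin{lem}\label{lem:wrappedhyp}
If $\cA_0$ consists of closed branes, then $\cW(M)$ satisfies hypotheses (a)--(d) of Theorem \ref{thm:recognition}.
\end{lem}
\begin{proof}
(a) The manifold $\widehat M$ is Weinstein. So $D\cW(M)$ is generated by finitely many cocores, and $\cW(M)$ is homologically smooth over $\Z$; see \cite{CDGG} and \cite[Section 1]{GPS}.

(b) It suffices to treat two Lagrangians. Their Legendrian ends project to Lagrangian immersions in $D$, which we may assume transverse. Over each of the finitely many intersections lies a sequence of Reeb chords, of degrees $d,d+2,d+4,\dots$ for some $d$. There are only finitely many other generators.

(c) For closed $L$, the Floer complex with any Lagrangian has finite rank. The trace $CF^n(L,L)\to\Z$ determines a map of $\cW(M)$-modules $\hom(-,L)\to\hom(L,-)^\vee[-n]$. This is a quasi-isomorphism by Poincar\'e duality, and it remains one on $D^\pi\cW(M)$.

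(d) For Weinstein manifolds, the closed-open map $SH^*(M;\K)\to\HH^*(\cW(M)\otimes\K)$ is an isomorphism \cite{Gan,CDGG}. The Morse--Bott spectral sequence for $SH^*$ \cite{SeiBias,GP2} starts from
\[ H^*(M;\K)\oplus\bigoplus_{j\geq1}H^{*-2j}(\partial W;\K). \]
In degree zero there is only the unit, and there is nothing in negative degrees. So $SH^0(M;\K)=\K$.
\end{proof}

\subsection{The closed-open string map}
The next statement goes back to Seidel \cite{SeiDef}. The class in it is the Borman--Sheridan class; see \cite[Section 6]{She} and \cite{GP1}. We give the argument in the case we need, where there is no bubbling.

\begin{prop}\label{prop:BS}
Let $\cA\subset\cF(A,D)$ be a full subcategory of incompressible Lagrangians with zero bounding cochains. Its deformation class lies in the image of
\[ SH^2(M;\Z)\xrightarrow{\ \mathcal{CO}\ }\HH^2(\cW(M))\longrightarrow\HH^2(\cA_0). \]
\end{prop}
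\begin{proof}
Let $H\colon A\to\R$ vanish outside $U$, and be a convex increasing function of $r$ in $U$, linear with slope $3/2$ near $D$. Perturb it to be non-degenerate, keeping its vector field tangent to $D$. Its orbits in $M$ generate the Floer complex of $\widehat M$ at slope $3/2$. Its other orbits are constant and lie on $D$. In the normal direction these are maxima with rotation number between 1 and 2, so they have degree at least 4.

We use almost complex structures which preserve $D$ and are of contact type along a level of $r$ in the linear region. Solutions not contained in $D$ then meet $D$ positively, and are regular for generic data. Solutions which avoid $D$ and have asymptotics in $M$ are confined by the integrated maximum principle. They are therefore the solutions counted in $\widehat M$. A non-stationary cylinder with an end in $M$ is regular, so it raises degree. This gives the following observation.
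\begin{quote}
$(*)$ If a chain of Floer cylinders has final output of degree at most 3, none of its orbits lies on $D$.
\end{quote}

Define a degree 2 cochain $b_0$ by counting solutions $u\colon\C\to A$ of Floer's equation, with $H$ turned off near $0$, such that $u(0)\in D$, the output orbit lies in $M$, and $u\cdot D=1$. For outputs of degree 3 these moduli spaces are one-dimensional. There are no spheres, and by $(*)$ breaking occurs only along orbits in $M$. The plane component meets $D$, so by positivity the cylinders do not. Hence $b_0$ is a cocycle, and gives a class in $SH^2(M;\Z)$.

Now count polygons with boundary on objects of $\cA$, with $u\cdot D=1$, and with an interior marked point $\zeta$ such that $u(\zeta)\in D$. We let the perturbation data depend on a parameter $t\in[0,\infty)$ as follows.
\begin{itemize}
\item At $t=0$ they are the data defining $\cA$, and do not depend on $\zeta$.
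\item For $t\geq1$ they do not depend on the stabilizing points, which we forget, and they preserve $D$ as above.
\item As $t\to\infty$, a neck carrying Floer's equation for $H$ is stretched around $\zeta$.
\end{itemize}
Consider the ends of the one-dimensional moduli spaces. At $t=0$, the signed number of positions for $\zeta$ on a rigid polygon is $u\cdot D=1$. So these ends contribute $\mu_1$.

At finite $t$, incompressibility excludes disc bubbles, and collisions of stabilizing points have codimension two. If the polygon splits in two, the component containing $\zeta$ meets $D$, so it must have intersection number 1. The other is then a polygon of $\cA_0$. These ends contribute a Hochschild coboundary.

At $t=\infty$, the polygon acquires an interior input. It is regular, so that input has degree at most 2. By $(*)$, all the orbits that appear lie in $M$, and by positivity only the plane meets $D$. These ends contribute the restriction of $\mathcal{CO}(b_0)$ to $\cA_0$. Thus $\kappa=\pm\mathcal{CO}(b_0)|_{\cA_0}$.
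\end{proof}

\section{Lagrangian tori in the complement of a theta divisor}

\subsection{A model for $(A,D)$}
Fix $\eps=10^{-3}$, and write $\ee(t)=e^{2\pi it}$. For $m\in\Z^n$, let $\rho_m$ be the PL function equal to 1 at $m$ and to 0 at the other lattice points. Every PL function $f$ satisfies $f(x)=\sum_m\rho_m(x)f(m)$.

Take $\tau>0$ and a periodic function $c\colon\Z^n\to U(1)$. On $(\C^*)^n$, with coordinates $w=e^{\xi+2\pi iy}$, put
\[ \theta_c(w)=\sum_{m}c_m e^{-\tau\phi(m)}w^m,\qquad Z(\xi)=\sum_m e^{m\cdot\xi-\tau\phi(m)}. \]
Let $\gamma\in\Gamma$ act by $\xi\mapsto\xi+\tau\beta_\gamma$, and call the quotient $A_\tau$. Reindexing the sums shows that $\gamma$ multiplies $\theta_c$ by $C_\gamma w^\gamma$ and $Z$ by $C_\gamma|w^\gamma|$, for a constant $C_\gamma>0$. So $\theta_c$ is a holomorphic section of a line bundle on $A_\tau$, with Hermitian norm $|\theta_c|/Z$. Let $D_c$ be its zero set and $M_c$ the complement.

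The function $\log Z$ has positive definite Hessian, and $x=\nabla\log Z$ satisfies $x(\xi+\tau\beta_\gamma)=x(\xi)+\gamma$. Hence $x$ is a global coordinate replacing $\xi$. The curvature form and its primitive on $M_c$ are then given by
\begin{equation}\label{eq:model}
 A_\tau=\R^n_x/\Gamma\times\R^n_y/\Z^n,\qquad\omega=\sum_i dx_i\wedge dy_i,\qquad\lambda_c=x\cdot dy-\frac1{2\pi}\,d\arg s_c,
\end{equation}
where
\[ s_c=\frac{\theta_c}{Z}=\sum_m c_m\,p_m(x)\,\ee(m\cdot y),\qquad p_m=\frac{e^{m\cdot\xi-\tau\phi(m)}}{Z}. \]
In particular, the polarization has type $(d_1,\dots,d_n)$. Note that $\sum p_m=1$ and $\sum p_m(x)\,m=x$.

\begin{lem}\label{lem:tropical}
For large $\tau$, every $D_c$ is smooth, and $\sum_m|p_m(x)-\rho_m(x)|\leq\eps$ for all $x$.
\end{lem}
\begin{proof}
Suppose that one of the claims fails at a sequence of points, with $\tau\to\infty$. Using $\Gamma$ and passing to a subsequence, we may assume that $\xi/\tau$ converges to some $\eta$. The lattice points minimizing $\phi(m)-\eta\cdot m$ are the vertices of a simplex $\sigma$. Since $\phi$ grows quadratically, $\sum_{m\notin\sigma}(1+|m|)p_m\to0$. On a further subsequence, $(p_m)$ converges to a probability vector $(p_m^\infty)$ on the vertices of $\sigma$, and $x$ converges to $x^\infty=\sum p_m^\infty m$. Then $p_m^\infty=\rho_m(x^\infty)$, so $\sum_m|p_m(x)-\rho_m(x)|\to0$.

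At a singular point of $D_c$ we would have $\sum c_m\ee(m\cdot y)\,p_m\cdot(1,m)=0$ in $\C^{n+1}$. In the limit this gives a non-trivial linear relation among the vectors $(1,m)$ for the vertices $m$ of $\sigma$, which is impossible.
\end{proof}

Fix such a $\tau$. We omit $c$ from the notation $s_c$, $\lambda_c$ when $c\equiv1$.

\begin{lem}\label{lem:moser}
There is a symplectomorphism $A_\tau\to A$ which takes $D_1$ to $D$, preserves the primitive on the complement up to an exact form, and preserves the grading up to homotopy. The Liouville manifolds $\widehat M_1$ and $\widehat M$ are isomorphic.
\end{lem}
\begin{proof}
Abelian varieties with an effective divisor of the given type are parametrized by a projective bundle over a family of tori over Siegel space. The singular divisors form a proper analytic subset of this connected manifold, and the positively curved metrics form a convex set. So the two pairs, with their metrics, are joined by a path of smooth pairs. This gives a Liouville homotopy, and proves the last claim.

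Apply Moser's argument to the derivative of the Chern connection along the path. It identifies the Hermitian line bundles together with their connections. The divisors then form an isotopy of symplectic submanifolds. This extends to a Hamiltonian isotopy, which lifts to the line bundle and preserves the connection. After these identifications, the ratio of the two sections is a null-homotopic map $M\to\C^*$. The primitives differ by a multiple of the differential of its argument, which is exact. The claim about gradings holds by continuity.
\end{proof}

We use this symplectomorphism to transfer Lagrangians from the model to $(A,D)$. It preserves exactness and intersection numbers with $D$. It need not preserve complex structures, but the triangle counts below will be independent of the complex structure.

\subsection{Graphs of convex functions}
Say that a smooth function $F$ is a \emph{$\delta$-smoothing} of a PL function $f$ if we can write $F=F^+-F^-$ and $f=f^+-f^-$, with $F^\pm$ smooth and convex, $f^\pm$ PL, and
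\[ \sup|F^+-f^+|+\sup|F^--f^-|\leq\delta. \]
No bound on derivatives is imposed. This will let us treat all multiples of $\phi$ at once.

\begin{lem}\label{lem:phase}
Let $f$ be a PL function with $f^\gamma-f\in\Aff$ for all $\gamma\in\Gamma$, and put $c_m=\ee(f(m))$. Let $F$ be a $3\eps$-smoothing of $f$ with $F-f$ periodic. Then the graph $\{y=-dF(x)\}$ descends to a Lagrangian torus $L(F)\subset A_\tau$. On this torus $|s_c|\geq\frac12$, and $\lambda_c=da$ for a function $a$ with $|a|\leq15\eps$.
\end{lem}
\begin{proof}
The graph descends because $dF(x+\gamma)-dF(x)\in\Z^n$. Fix $x$, let $\ell$ be the affine function tangent to $F$ at $x$, and put $\delta_m=f(m)-\ell(m)$.

Suppose first that $F$ is convex and $|F-f|\leq\delta$. Then $\delta_m\geq-\delta$ for all $m$, so $|\delta_m|\leq\delta_m+2\delta$. Also $\sum\rho_m(x)\delta_m=f(x)-F(x)\leq\delta$. Therefore $\sum\rho_m(x)|\delta_m|\leq3\delta$. In general, applying this to $F^+$ and $F^-$ gives $\sum\rho_m(x)|\delta_m|\leq9\eps$.

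At $y=-dF(x)$ we have $\ell(m)=F(x)+x\cdot y-m\cdot y$. Hence
\[ s_c=\ee\big(F(x)+x\cdot y\big)\,\Sigma(x),\qquad\Sigma(x)=\sum_m p_m(x)\,\ee(\delta_m). \]
The function $\Sigma$ is periodic, and by Lemma \ref{lem:tropical},
\[ |\Sigma-1|\leq\eps+2\pi\cdot 9\eps<60\eps. \]
On the graph, $d(F+x\cdot y)=x\cdot dy$. By \eqref{eq:model}, we may take $a=-\frac1{2\pi}\arg\Sigma$.
\end{proof}

For $j\in\Z$, choose smooth functions $\phi_j$ with positive definite Hessian, such that $\phi_j-\phi$ is periodic and $\sum_j\sup|\phi_j-\phi|\leq\eps$. To obtain them, convolve $\phi$ with a narrow even mollifier, and take a convex combination of the result with $Q$, giving $Q$ a small weight. Define $F_k$ by $F_0=0$ and $F_k-F_{k-1}=\phi_k$. Then $F_k$ is an $\eps$-smoothing of $k\phi$. Put
\[ L_k=L(F_k)\quad(k\in\Z),\qquad L_\infty=\{x=0\}. \]
On $L_\infty$ we have $|s-1|\leq\eps$, so the conclusions of Lemma \ref{lem:phase} hold for $L_\infty$ as well. All these tori are exact and incompressible. They lie in the compact set $\{|s|\geq\frac12\}$, which we may assume is in the interior of $W$.

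Interpolating linearly between $F_k$ and $kQ$ deforms the $L_k$ to affine tori. Throughout the deformation, for $i<j\leq\infty$, any lifts of $L_i$ and $L_j$ to $\R^{2n}$ meet transversely in one point. Choose linear coordinates $x$ in which $Q$ has the identity as Hessian, and dual coordinates $y$. The lifts of the affine tori are then products of $n$ lines of slope $-k$ in $\C$. Give them gradings and translation-invariant spin structures depending continuously on $k\in(-\infty,\infty]$, and carry these back along the deformation. Then $CF^*(L_i,L_j)$ is concentrated in degree 0 for $i<j\leq\infty$. We use no Hamiltonian perturbation in the Floer data for these pairs.

\subsection{Triangles and multiplication of theta-functions}
The lifts of $L_k$ are the graphs of $-d\Phi$ with $\Phi\in F_k+\Aff$. Take lifts $\Phi_0$, $\Phi_1$ of $L_i$, $L_j$, where $i<j<\infty$, and write $\Phi_1-\Phi_0=F_j-F_i+\ell$. We label this pair by
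\[ g=\langle(j-i)\phi+\ell\rangle\in\Theta_{j-i}. \]
Deck transformations in $\Z^n$ preserve the label, and those in $\Gamma$ translate it. So $CF(L_i,L_j)$ has a basis $x_g$ indexed by $\Theta_{j-i}/\Gamma$. The complex $CF(L_i,L_\infty)$ has a single generator $x_\infty$.

A triangle in $A$ with boundary on three of our tori determines a triple of lifts, up to deck transformations.

\begin{lem}\label{lem:exponent}
Let $i<j<k\leq\infty$, and let $u$ be a triangle with boundary on lifts of $L_i,L_j,L_k$, the first pair having label $g$. If $k<\infty$ and the second pair has label $h$, then $u\cdot D=\min(g+h)$. If $k=\infty$ and the third lift is $\{x=0\}$, then $u\cdot D=g(0)$.
\end{lem}
\begin{proof}
By \eqref{eq:model}, $u\cdot D=\int u^*\omega-\int_{\partial u}\lambda$. By Lemma \ref{lem:phase}, the last term has absolute value at most $90\eps$. On the graph of $-d\Phi$, the primitive $-y\cdot dx$ of $\omega$ equals $d\Phi$. The corners lie over the minima of the differences of the $\Phi$'s. So for $k<\infty$, Stokes's theorem gives
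\begin{equation}\label{eq:area}
 \int u^*\omega=\min(\Phi_2-\Phi_0)-\min(\Phi_1-\Phi_0)-\min(\Phi_2-\Phi_1).
\end{equation}
This is within $3\eps$ of $\min(g+h)$. For $k=\infty$ the area is $(\Phi_1-\Phi_0)(0)-\min(\Phi_1-\Phi_0)$, which is within $2\eps$ of $g(0)$. In either case the two integers in the statement differ by less than 1.
\end{proof}

\begin{lem}\label{lem:count}
The signs of the generators can be chosen so that, for every triple of lifts of $L_i,L_j,L_k$ with $i<j<k\leq\infty$, the signed count of triangles is $+1$.
\end{lem}
\begin{proof}
We first note that the count is unchanged by one-parameter variations of the perturbation data, and by the deformation to affine tori. The area is bounded in such a family. There are no non-constant holomorphic spheres or discs. A strip which breaks off has both ends at the same point of $\R^{2n}$, so it has zero area and is constant. Such discs and strips also have zero intersection number with the auxiliary divisors, so they cannot carry stabilizing points. Collisions of stabilizing points have codimension two. We may therefore make the data independent of the stabilizing points, forget those points, and deform to affine tori and the standard complex structure of $\C^n$.

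The problem is now a product of $n$ planar problems, each with lines of slopes $-i,-j,-k$. Each has exactly one solution: a Riemann map, or a constant map if the three lines are concurrent. The linearized operator is $\bar\partial$ with constant boundary conditions, and depends only on the slopes. In each factor it has rank one and index zero, so it is invertible \cite[Section 11]{SeiBook}. Hence the count is $\pm1$.

Trivialize the orientation lines of the intersection points in a way that is translation-invariant and continuous in the pair of slopes. The space of ordered triples of slopes is connected, so the sign is the same in all cases. If it is $-1$, replace every generator by its negative.
\end{proof}

To compute a product, fix two of the three lifts and sum over the choices of the third. These choices are indexed by $\Gamma$. The last two lemmas give the following.

\begin{prop}\label{prop:products}
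In $\cF(A,D)$ one has
\[ \mu^2(x_h,x_g)=\sum_{\gamma\in\Gamma}q^{\min(g+h^\gamma)}\,x_{\langle g+h^\gamma\rangle},\qquad \mu^2(x_\infty,x_g)=\sum_{\gamma\in\Gamma}q^{g(\gamma)}\,x_\infty. \]
\end{prop}

By \eqref{eq:theta} and Lemma \ref{lem:cohomology}, the assignment $x_g\mapsto\vartheta_g$ thus identifies $\hom(L_i,L_j)$ with $S_{j-i}$ for integers $i<j$, compatibly with products. The other operations along increasing sequences of indices vanish for degree reasons.

\section{The mirror functor}

Let $\cA\subset\cF(A,D)$ be the full subcategory on the $L_k$ with $k\in\Z$. For an $\cA$-module $N$, define a complex of quasi-coherent sheaves on $X$ by
\[ \Psi(N)=\bigoplus_{r\geq0}\ \bigoplus_{k_0<\dots<k_r}N(L_{k_r})\otimes S_{k_r-k_{r-1}}[1]\otimes\dots\otimes S_{k_1-k_0}[1]\otimes\cO(k_0), \]
with the bar differential. This is a dg functor, and it commutes with base change. Composing it with the Yoneda functor $K\mapsto\hom(-,K)|_\cA$ defines $\Psi$ on $\cF(A,D)$. The same formula modulo $q$ defines it on $\cF(M)$.

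The complex $\Psi(N)$ is the sheafification of the complex of graded $S$-modules obtained by writing $S(k_0)$ in place of $\cO(k_0)$. The part of that complex in weight $d$ is a bar resolution of $N(L_{-d})$. Sheafification is exact, so the cohomology sheaves are
\begin{equation}\label{eq:cohsheaves}
 \mathcal H^i\Psi(N)=\Big(\bigoplus_d H^iN(L_{-d})\Big)^{\sim},
\end{equation}
naturally in $N$. Only large $d$ matters here. It follows that $\Psi(L_k)\simeq\cO(k)$, and that $\Psi(x_g)$ is multiplication by $\vartheta_g$. Comparing Proposition \ref{prop:products} with \eqref{eq:thetalocal} at $z=1$ shows that $\Psi(L_\infty)\simeq\cO_o$, and that $\Psi(x_\infty)$ is a surjection $\cO(k)\to\cO_o$.

\begin{prop}\label{prop:ff}
The functor $\Psi$ is cohomologically full and faithful on $\cA$.
\end{prop}
\begin{proof}
The map $\hom(L_i,L_j)\to R\Hom(\cO(i),\cO(j))$ is a map of perfect complexes over $R$. So it suffices to treat its reductions to the residue fields $\K=R/(p,q)$. We now work in $\cF(M)\otimes\K$ and on $X_\K$, where $o$ is a smooth point.

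\emph{Step 1: $\Psi$ is an isomorphism on $HF^*(L_\infty,L_\infty)$.} A finite-dimensional $\K[z^{\pm1}]$-module $E$ can be viewed as a local system on $L_\infty$, and so defines a module $CF(-,(L_\infty,E))$ over $\cF(M)\otimes\K$. It can also be viewed as a sheaf on the open torus $\Spec\K[z^{\pm1}]\subset X_\K$.

Identify $CF(L_i,(L_\infty,E))$ with $E$ using the lift $(0,-dF_i(0))$ of the intersection point. Consider the triangles giving the $\gamma$ term of $\mu^2(x_\infty,x_g)$. Their side on $\{x=0\}$ runs from $-dF_j(0)$ to $-dF_i(0)+u(g^\gamma)$. With the appropriate convention for holonomy, $x_g$ therefore acts on $E$ by
\[ \sum_{\gamma:\,g(\gamma)=0}z^{u(g^\gamma)}. \]
This is \eqref{eq:thetalocal} at $q=0$. By \eqref{eq:cohsheaves}, $\Psi(L_\infty,E)\simeq E$, naturally in $E$.

Any class in $\Ext^1(\cO_o,\cO_o)$ is represented by an extension $0\to\K\to E\to\K\to0$. This extension gives a short exact sequence of modules over $\cF(M)\otimes\K$. By Yoneda's lemma, its connecting morphism is an element of $HF^1(L_\infty,L_\infty)$, and $\Psi$ maps that element to the given class. The algebra $\Ext^*(\cO_o,\cO_o)$ is generated in degree one, so $\Psi$ maps $HF^*(L_\infty,L_\infty)$ onto it. Both have dimension $2^n$, because $L_\infty$ is an exact torus.

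\emph{Step 2: $\Psi$ is non-zero on $HF^n(L_i,L_i)$.} Let $x_\infty^\vee$ generate $HF^n(L_\infty,L_i)$. By Poincar\'e duality, $x_\infty x_\infty^\vee\neq0$ in $HF^n(L_\infty,L_\infty)$. Step 1 then shows that $\Psi(x_\infty^\vee)\neq0$ in $\Ext^n(\cO_o,\cO(i))$. The dualizing sheaf of $X_\K$ is trivial, and $\Psi(x_\infty)$ spans $\Hom(\cO(i),\cO_o)$. So Serre duality gives $\Psi(x_\infty^\vee x_\infty)\neq0$.

\emph{Step 3.} Let $0\neq a\in HF^*(L_i,L_j)$ be homogeneous. By Poincar\'e duality there is an $a'$ such that $a'a$ spans $HF^n(L_i,L_i)$. By Step 2, $\Psi(a)\neq0$. Thus $\Psi$ is injective. The source and target have equal dimensions: for $i\leq j$ by Lemma \ref{lem:cohomology}, and for $i>j$ by duality on both sides.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, clauses (i)--(iii)]
Clause (i) was shown above. By Proposition \ref{prop:ff} and (B1), $\Psi$ identifies $\cA$ with a full split-generating subcategory of the perfect complexes on $X$. Lemma \ref{lem:wrappedhyp} and Proposition \ref{prop:BS} supply the other hypotheses of Theorem \ref{thm:recognition}, with $\cW=\cW(M)$ and $\cF=\cF(A,D)$.

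That theorem shows that $\cA$ split-generates $\cF(A,D)$. Hence $\Psi$ takes values in perfect complexes, and (ii) holds. Closed branes have bounded Floer cohomology, so $\cA_0$ split-generates $\cF(M)$. This gives (iii).
\end{proof}

\section{The wrapped Fukaya category}\label{sec:wrapped}

Theorem \ref{thm:recognition} has also given us an equivalence
\[ \res\colon D^\pi\cW(M)\to D^b\Coh(X_0) \]
extending the one in (iii). It remains to show that $D\cW(M)$ is split-closed. By Lemma \ref{lem:moser} we may work in the model $M=M_1$. By (B4), it suffices to show that the classes $[\res K]$ of Lagrangians $K$ generate $G_0(X_0)$. We can compute these classes because $HF^i(L_{-k},K)=H^i((\res K)(k))$, which implies
\begin{equation}\label{eq:ressheaves}
 \mathcal H^i(\res K)=\Big(\bigoplus_{k\gg0}HF^i(L_{-k},K)\Big)^\sim.
\end{equation}

For a vertex $v$ of $\cT$, the toric divisors $Y_m\subset X_v$ are indexed by the neighbors $m$ of $v$.

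\begin{prop}\label{prop:real}
Suppose that $v$ and its neighbors are distinct modulo $\Gamma$. For any integers $a_m$, there is a brane $\Delta\in\cW(M)$ such that $[\res\Delta]$ is the class of $\cO_{X_v}(-\sum a_mY_m)$.
\end{prop}
\begin{proof}
\emph{Step 1: moving the divisor.} Let $f$ be the periodic PL function with $f(m)=a_m-\frac12$ at the neighbors $m$ of $v$ and their translates, and $f=0$ at all other lattice points. In particular $f(v)=0$. Choose an integer $k_0>0$ such that $k_0\phi-f$ is convex, with the same domains of linearity as $\phi$. Choose a function $\psi$ with positive definite Hessian which differs from $k_0\phi-f$ by a periodic function of size at most $\eps$. Then $\tilde f=-F_{-k_0}-\psi$ is a periodic $2\eps$-smoothing of $f$.

For $t\in[0,1]$, put $c(t)=\ee(tf)$, and consider the Hamiltonian isotopy
\[ \eta_t(x,y)=(x,\,y-t\,d\tilde f(x)). \]
It takes $L_k$ to $L(F_k+t\tilde f)$. Let $C$ be the closure of $\bigcup_{k\in\Z}L_k$. By Lemma \ref{lem:phase}, $|s_{c(t)}|\geq\frac12$ on $\eta_t(C)$. Near $C$, the form $\eta_t^*\lambda_{c(t)}-\lambda$ is the differential of the single-valued function
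\[ t\,(\tilde f-x\cdot d\tilde f)-\frac1{2\pi}\arg\frac{s_{c(t)}\circ\eta_t}{s}, \]
where the branch of the argument is continued from $t=0$.

The divisors $D_{c(t)}$ are smooth, so the $\widehat M_{c(t)}$ form a Liouville homotopy. After trivializing this homotopy, the $\eta_t$ form an isotopy of exact embeddings of a neighborhood of $C$. Near $C$, it extends to a compactly supported Hamiltonian isotopy. Putting $c=c(1)$, we obtain a Liouville isomorphism $\widehat M\to\widehat M_c$ which agrees with $\eta_1$ near $C$. So we may work in $M_c$, with $L_k$ replaced by $L(F_k+\tilde f)$ and with the same labels for the generators $x_g$.

\emph{Step 2: the Lagrangian.} We have $c_m=\pm1$, so $s_c$ is real on $\{y=0\}$. Over the star of $v$ it is within $\eps$ of $2\rho_v-1$ there. Let $\Delta$ be the component of $\{y=0\}\setminus D_c$ containing $(v,0)$. It is the homeomorphic image of a subset of $\R^n$, also called $\Delta$, with
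\[ \{\rho_v\geq\tfrac23\}\subset\Delta\subset\{\rho_v>\tfrac13\}. \]
By \eqref{eq:model}, $\lambda_c$ vanishes on $\Delta$. Since $\Delta$ is closed in $M_c$, it determines an exact conical Lagrangian in $\widehat M_c$. It inherits a grading and a spin structure from $\{y=0\}$.

\emph{Step 3: generators.} Let $k\geq k_0$. The lifts of $L(F_{-k}+\tilde f)$ are the graphs of $d\tilde h_u$, for $u\in\Z^n$, where
\[ \tilde h_u=F_{-k_0}-F_{-k}+\psi+u\cdot x. \]
This function has positive definite Hessian, and is within $2\eps$ of $h_u=k\phi-f+u\cdot x$. Each lift meets $\{y=0\}$ once, in degree zero, at the minimum $x_u$ of $\tilde h_u$. We have
\[ \sum_m\rho_m(x_u)\big(h_u(m)-\min h_u\big)=h_u(x_u)-\min h_u\leq4\eps. \]
Since $h_u(\Z^n)\subset\frac12\Z$, the vertices at which $h_u$ is not minimal have total weight $\sum\rho_m(x_u)\leq8\eps$.

If $h_u$ is not minimal at $v$, it follows that $x_u\notin\Delta$. If $h_u$ is minimal at $v$, then $v$ is its only minimum, because $h_u(m)-h_u(v)\in\frac12+\Z$ at the neighbors. In that case $x_u\in\Delta$. So $HF^*(L_{-k},\Delta)$ is free and concentrated in degree zero, with a basis indexed by those $u$ for which
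\[ k\phi(m)-k\phi(v)+u\cdot(m-v)\geq a_m\quad\text{for all neighbors $m$ of $v$.} \]
These $u$ are exactly the weights of $H^0(X_v,\cO(k)(-\sum a_mY_m))$.

\emph{Step 4: the module structure.} Consider a triangle contributing to the product of the generator $u$ with some $x_g$. Lift it so that its third side lies on $\Delta\subset\R^n$, and let $g^\gamma$ be the label of its first two sides. The output generator is then indexed by $u+u(g^\gamma)$. The triangle lies in $M_c$, so its area is the integral of $\lambda_c$ over its boundary. By Lemma \ref{lem:phase} this is at most $60\eps$ in absolute value. By \eqref{eq:area}, the area is within $6\eps$ of
\[ \min(g^\gamma+h_u)-\min h_u\in\tfrac12\Z. \]
This number must therefore vanish. As $h_u$ is minimal only at $v$, we conclude that $g^\gamma(v)=0$.

By the hypothesis on $\Gamma$, at most one translate of $g$ vanishes at $v$. The restriction map $S/q\to S_v=\bigoplus_kH^0(X_v,\cO(k))$ sends $\vartheta_g$ to the monomial of that translate if there is one, and to zero otherwise. So we have shown that $\bigoplus_{k\geq k_0}HF^0(L_{-k},\Delta)$ is an $S_v$-module, graded by $(k,u)\in\Z\times\Z^n$. By \eqref{eq:ressheaves}, $\res\Delta$ is a torus-equivariant coherent sheaf on $X_v$. Step 3 and Lemma \ref{lem:G0}(b) identify its class.
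\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, clause (iv)]
Choose a finite-index subgroup $\Gamma'\subset\Gamma$ for which the hypothesis of Proposition \ref{prop:real} holds at every vertex. Keeping $\phi$, $\tau$ and the $F_k$ fixed, we obtain finite coverings $M'\to M$ and $\varpi\colon X_0'\to X_0$. Here $\tau$ is taken large enough for Lemma \ref{lem:tropical} to apply to $\Gamma'$. By Proposition \ref{prop:real} and Lemma \ref{lem:G0}(a), classes of Lagrangians generate $G_0(X_0')$.

Lift a Weinstein structure from $\widehat M$ to $\widehat M'$. The lifts $K'$ of the cocores $K$ generate $D\cW(M')$ \cite{CDGG,GPS}, so their classes generate $G_0(X_0')$. The torus $L_k'$ is the full preimage of $L_k$. Using pulled-back perturbation data, strips and triangles lift uniquely. Thus
\[ HF^*(L_{-k},K)=HF^*(L_{-k}',K'), \]
with $\vartheta_g$ acting as $\sum_{\gamma\in\Gamma/\Gamma'}\vartheta'_{g^\gamma}=\varpi^*\vartheta_g$. By \eqref{eq:ressheaves}, $[\res K]=\varpi_*[\res K']$.

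The map $\varpi_*\colon G_0(X_0')\to G_0(X_0)$ is surjective by Lemma \ref{lem:G0}(a). So the classes $[\res K]$ generate $G_0(X_0)$, and $D\cW(M)$ is split-closed by (B4).
\end{proof}

\end{document}
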